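\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HFL}{\operatorname{HF}^{\mathit{loc}}}
\newcommand{\hH}{\widehat{\operatorname{H}}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\mathit{id}}
\newcommand{\const}{\mathit{const}}

\begin{document}

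\title{The Growth Exponent in the Conley Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D40, 37J46, 37C35}

\begin{abstract}
We prove that every Hamiltonian diffeomorphism of a closed symplectically
aspherical manifold has at least $\const\cdot T^2/\log T$ geometrically
distinct periodic orbits of period at most $T$. No non-degeneracy is assumed.
The exponent two is optimal, as we show by an example on every closed oriented
surface. On a closed, simply connected, monotone manifold, the same lower bound
holds for every strongly non-degenerate Hamiltonian diffeomorphism with a
periodic point that is not fixed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Conley conjecture, proved by Hingston \cite{Hi} for tori and by Ginzburg
\cite{Gi} for all closed symplectically aspherical manifolds, a Hamiltonian
diffeomorphism of such a manifold has infinitely many periodic orbits. We show
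that the number of these orbits grows at least quadratically with the period,
up to a logarithmic factor, and that no larger exponent is possible in general.

\subsection{Principal results}
For a diffeomorphism $\varphi$, let $N(k)$ be the number, possibly infinite, of
its orbits of minimal period $k$, and set
$$
P(T)=\sum_{k\leq T}N(k).
$$
Thus an orbit is counted once: neither its individual points nor its iterations
are counted separately. Throughout, $\const$ denotes a positive constant which
may depend on $\varphi$.

\begin{Theorem}\label{thm:main}
Let $W$ be a closed symplectically aspherical manifold and let $\varphi$ be a
Hamiltonian diffeomorphism of $W$ with isolated fixed points. Then there is a
prime $l$ such that
$$
N(p)+N(lp)\geq\const\cdot p
$$
for all sufficiently large primes $p$.
\end{Theorem}

The hypotheses are those of \cite[Theorem 1.1]{Gi}, whose conclusion is that
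$N(k)>0$ for infinitely many $k$. Since the sum of the primes up to $X$ is
asymptotic to $X^2/(2\log X)$, and $P\equiv\infty$ when the fixed points are
not isolated, we obtain

\begin{Corollary}\label{cor:main}
For every Hamiltonian diffeomorphism of a closed symplectically aspherical
manifold,
\begin{equation}\label{eq:growth}
P(T)\geq \const\cdot\frac{T^2}{\log T}\quad\text{for all large $T$.}
\end{equation}
In particular, $\liminf_{T\to\infty}\log P(T)/\log T\geq 2$.
\end{Corollary}

Problem 1 of \cite{Al} asks whether the last inequality holds for every
Hamiltonian diffeomorphism with infinitely many periodic orbits, and the
aspherical case is singled out there. The corollary settles that case.

Since \cite{Gi}, the Conley conjecture has been extended to larger classes of
manifolds; see \cite{GG:survey,GG:rev}. The known arguments, however, yield at
best one new orbit for each prime. This amounts to $T/\log T$ orbits, or
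$T^2/\log T$ periodic \emph{points}; see \cite{SZ,Ke,Sh,BSWX}. To our
knowledge, no better general bound was available above dimension two, even for
non-degenerate maps of tori. Theorem \ref{thm:main} gives $T^3/\log T$ periodic
points. For surfaces, strong lower bounds are known by two-dimensional methods;
see \cite{FH,LC}.

The linear rate in Theorem \ref{thm:main} and the exponent in Corollary
\ref{cor:main} are sharp:

\begin{Theorem}\label{thm:example}
Every closed symplectic surface admits a $C^\infty$ Hamiltonian diffeomorphism
with $N(k)\leq\const\cdot k$ for all $k$, and hence with $P(T)=O(T^2)$.
\end{Theorem}

The method also applies to manifolds, such as $\mathbb{CP}^n$, for which the
Conley conjecture fails. We call $\varphi$ \emph{strongly non-degenerate} if
all its iterations are non-degenerate.

\begin{Theorem}\label{thm:monotone}
Let $\varphi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a
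closed monotone symplectic manifold $W$. If $\varphi$ has a contractible orbit
of minimal period $l>1$, then
$$
\sum_{d\mid l}N(dp)\geq\const\cdot p
$$
for all sufficiently large primes $p$. In particular, when $W$ is simply
connected, either \eqref{eq:growth} holds, or $\varphi$ has finitely many
periodic points and all of them are fixed.
\end{Theorem}

In contrast with Shelukhin's theorem on the Hofer--Zehnder conjecture,
\cite{Sh}, nothing is required here of the quantum homology of $W$.

We do not know whether the logarithm in \eqref{eq:growth} can always be
removed, nor whether quadratic growth occurs on aspherical manifolds of
dimension greater than two. In the direction of the first question, we prove

\begin{Theorem}\label{thm:log}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed symplectically
aspherical manifold, and let $l$ be an odd prime such that $\varphi^l$ is
non-degenerate. Assume that, among the contractible orbits of minimal period
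$l$ with some action $c$, the numbers of orbits of even and of odd
Conley--Zehnder index differ. Then $\limsup_{T\to\infty}P(T)/T^2>0$.
\end{Theorem}

\subsection{Methods}
Let $H$ be a one-periodic Hamiltonian generating $\varphi$. The time shift
$t\mapsto t+1$ induces an operator $\sigma$ on the filtered Floer homology of
every iteration of $H$. The eigenspaces of this operator were introduced into
Hofer geometry by Polterovich and Shelukhin, \cite{PS}.

Our main observation is that $\sigma$ becomes the identity once the action is
allowed to increase by a constant \emph{independent of the order of iteration}.
The obvious homotopy from $\sigma$ to the identity moves all $k$ copies of $H$
at once, and the resulting estimate is linear in $k$. We move the copies one at
a time, in the spirit of Bangert's deformation of iterated loops; cf.\
\cite{BK}. It follows that $\sigma$ can act non-trivially on the homology of an
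action interval only if an end-point of the interval is within bounded distance
of the action spectrum.

On the other hand, the proof of the Conley conjecture provides a homologically
non-trivial orbit of some minimal period $l>1$, and $\sigma$ permutes its
points. Using the Smith theory of Seidel, \cite{Se}, and Shelukhin and Zhao,
\cite{ShZ}, we show that at period $lp$ this non-trivial action persists while
the end-points of the interval travel a distance proportional to $p$. Hence the
number of action values, and therefore of orbits, is at least proportional
to~$p$.

The idea of playing Smith theory against a uniform bound on the length of bars
is due to Shelukhin, \cite{Sh}, who obtains such a bound from semi-simplicity
of quantum homology. On an aspherical manifold the bars need not be bounded,
and we use instead the part of the homology on which $\sigma$ is not unipotent.
See also \cite{Su,BSWX} for Smith theory applied to non-contractible orbits,
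and \cite{ACPS} for intervals in the closure of the mean action spectrum.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains our conventions and the results we quote. In
Section \ref{sec:proof}, we reduce Theorem \ref{thm:main} to three
propositions, which are proved in Sections \ref{sec:visible}--\ref{sec:smith}.
Theorems \ref{thm:monotone} and \ref{thm:log} are proved in Section
\ref{sec:further}, and Theorem \ref{thm:example} in Section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
The manifold $(W^{2n},\omega)$, $n\geq1$, is closed and connected. It is either
\emph{symplectically aspherical}, meaning that $\omega$ and $c_1$ vanish on
$\pi_2(W)$, or \emph{monotone}, meaning that they are non-zero and positively
proportional there. In the latter case, $\omega(\pi_2(W))=\lambda\Z$ with
$\lambda>0$.

Set $S^1_k=\R/k\Z$ and fix a Hamiltonian $H\colon S^1_1\times W\to\R$
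generating $\varphi$. Adding a constant and reparametrizing time, we arrange
that $H\geq0$ and that $H_t\equiv0$ for $t$ near $0$. Put
$$
\|H\|=\int_0^1\max_W H_t\,dt,\qquad D=2\|H\|+1.
$$
As in \cite{Gi}, $H^{(k)}$ stands for $H$ regarded as a $k$-periodic
Hamiltonian. The action of a contractible loop $x\colon S^1_k\to W$ with
capping $z$ is
$$
A(x)=-\int_z\omega+\int_0^kH_t(x(t))\,dt,
$$
and $\CS(H^{(k)})$ is the action spectrum. In Floer-theoretic statements all
orbits of $H$ are contractible, and capped if $W$ is monotone. We identify a
$k$-periodic orbit of $H$ with its initial point in $\Fix(\varphi^k)$. When $W$
is aspherical, all points of one orbit of $\varphi$ have the same action.

\subsection{Floer homology}
A \emph{window} is a bounded open interval $I$ with end-points outside the
action spectrum. We denote by $\HF^I_*(H^{(k)};\F)$ the filtered Floer homology
over a field $\F$, graded so that the fundamental class has degree $n$. For
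$a\leq a'$ and $b\leq b'$ there is a natural map
$$
\iota\colon\HF_*^{(a,\,b)}(H^{(k)};\F)\to\HF_*^{(a',\,b')}(H^{(k)};\F).
$$
For windows $(a,b)$, $(a,c)$, $(b,c)$ these maps fit into a long exact
sequence. In particular, $\iota$ is an isomorphism when $[a,a']$ and $[b,b']$
miss the spectrum.

The shift $x(t)\mapsto x(t+1)$ preserves $H^{(k)}$ and the action, and changes
only the auxiliary data. It therefore induces an automorphism $\sigma$ of
$\HF^I_*(H^{(k)};\F)$ commuting with $\iota$; see \cite{PS}.

We need the following properties of the local Floer homology $\HFL_*$ of an
isolated orbit, for aspherical $W$; see \cite[Section 3]{Gi} and
\cite{GG:gap,Sh}.

\begin{itemize}
\item[(LF1)] If $\Fix(\varphi^k)$ is finite and the window $I$ contains a
single action value, then $\HF^I_*(H^{(k)};\F)$ is the direct sum of the groups
$\HFL_*(H^{(k)},y;\F)$ over the orbits $y$ with that action. The map $\sigma$
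carries the summand of $y$ to the summand of $\varphi(y)$. By the exact
sequences, non-zero Floer homology in degree $j$, total or in any window,
forces an orbit in that range of actions with $\HFL_j\neq0$.

\item[(LF2)] Local Floer homology is the homology of a finitely generated free
complex over $\Z$. Hence, if it is non-zero in some degree over $\Q$, it is
non-zero in that degree over every field. We call an orbit \emph{visible} when
its local Floer homology over $\Q$ is non-zero.

\item[(LF3)] Let $y$ be an isolated fixed point of $\varphi^l$. For every
sufficiently large prime $p$, it is an isolated fixed point of $\varphi^{lp}$,
and $\HFL_*(H^{(lp)},y;\F)$ is isomorphic to $\HFL_*(H^{(l)},y;\F)$ up to a
shift of degree. It suffices that no Floquet multiplier of $y$ be a primitive
$p$-th root of unity. This is \cite[Theorem 1.1]{GG:gap}, which holds over any
field; cf.\ \cite{Sh}.
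\end{itemize}

\subsection{Tate homology}\label{sec:tate}
Let $k=lp$, where $p$ is an odd prime not dividing $l$, and let the
coefficients be $\F_p$. We assume that an $l$-periodic orbit is contractible
whenever its $p$-th iteration is. This is automatic for large $p$ when
$\Fix(\varphi^l)$ is finite. The operator $\tau=\sigma^l$ generates an action
of $\Z/p$ on
$$
V^I=\HF^I_*(H^{(k)};\F_p).
$$
For a representation $V$ of this group, set
$\mathcal N=1+\tau+\dots+\tau^{p-1}$ and
$$
\hH(V)=\frac{\ker(1-\tau)}{\im\mathcal N}\oplus
\frac{\ker\mathcal N}{\im(1-\tau)}.
$$
Then $\dim\hH(V)\leq2\dim V$, and $\hH(V)=0$ when $V$ is free.

We recall the Tate complex of \cite{Se,ShZ,Sh}. These papers use cohomology;
one passes to our conventions by inverting the Hamiltonian. First replace $H$
by a close \emph{one-periodic} Hamiltonian whose $k$-th iteration is
non-degenerate; see \cite{Ro}. We only compare finitely many windows at a time,
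and take the perturbation small enough for all of them. The complex is
$$
\CF^I_*(H^{(k)};\F_p)\otimes\F_p[u,u^{-1}]\langle\theta\rangle,
\qquad \deg u=-2,\quad\deg\theta=-1,\quad\theta^2=0 .
$$
Its differential counts Floer trajectories coupled to gradient lines on
$S^\infty$. It is defined by a family of almost complex structures $J_{z,t}$,
$z\in S^\infty$, which is invariant under $\Z/p$ acting simultaneously on
$S^\infty$ and by $t\mapsto t+l$. The differential is $u$-linear, does not
increase the action, and does not decrease the \emph{weight}, where
$u^i\theta^j$ has weight $2i+j$. Its component of weight zero is the Floer
differential, and its component of weight one induces alternately $1-\tau$ and
$\mathcal N$.

The homology is two-periodic. Let $\CT^I$ be the sum of its parts of degrees
$0$ and $1$, a finite-dimensional vector space over $\F_p$.

The shift $t\mapsto t+1$ preserves $H$ and commutes with $t\mapsto t+l$. Hence
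it identifies the complex of $J_{z,t}$ with the complex of $J_{z,t+1}$. We
compose this identification with the equivariant continuation map back to
$J_{z,t}$, keeping the Hamiltonian fixed. The result is a $u$-linear chain map
which respects the action and weight filtrations, and induces $\sigma$ on the
homology of the associated graded complex for the weight filtration. We denote
it by $\sigma$ as well. The two filtrations give the following properties.

\begin{itemize}
\item[(T1)] The spaces $\CT^{(a,\,b)}$, $\CT^{(a,\,c)}$, $\CT^{(b,\,c)}$ form
an exact triangle, whose maps commute with $\sigma$.

\item[(T2)] The space $\CT^I$ has a $\sigma$-invariant filtration whose
associated graded space is, $\sigma$-equivariantly, a subquotient of
$\hH(V^I)$.
\end{itemize}

Indeed, $\hH(V^I)$ is the second page of the weight spectral sequence in
degrees $0$ and $1$, and the filtration is finite in each degree. The next two
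properties are the substantial results that we quote. Both come from the
equivariant pair-of-pants product, and neither involves $\sigma$.

\begin{itemize}
\item[(T3)] (Shelukhin--Zhao, \cite[Theorem 1]{ShZ}.) If $W$ is aspherical and
$pI$ is a window for $H^{(k)}$, then
$$
\dim\CT^{pI}=2\dim\HF^I_*(H^{(l)};\F_p).
$$

\item[(T4)] (Shelukhin, \cite{Sh}.) Let $W$ be monotone and $H^{(k)}$
non-degenerate, and let $\beta_1,\dots,\beta_r$ be the lengths of the finite
bars of $H^{(l)}$ over $\F_p$. Then the positive finite bar lengths of the Tate
complex, taken over the Novikov field with coefficients in $\F_p((u))$, are
$p\beta_1,\dots,p\beta_r$, each occurring twice.
\end{itemize}

For an operator $\sigma$ on a finite-dimensional space $V$, let $V^\sharp$ be
the largest invariant subspace on which $\sigma-1$ is invertible. The functor
$V\mapsto V^\sharp$ is exact, and $V^\sharp=0$ if and only if $\sigma$ is
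unipotent.

\begin{Lemma}\label{lemma:cyclic}
Let $V$ be a direct sum of $l>1$ non-zero vector spaces over $\F_p$, cyclically
permuted by an automorphism $\sigma$. If $p\nmid l$, then $V^\sharp\neq0$.
\end{Lemma}

\begin{proof}
The characteristic polynomial of $\sigma$ is a polynomial in $t^l$. Its roots
are thus invariant under multiplication by the $l$ distinct $l$-th roots of
unity, and cannot all be equal to one.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The theorem follows from three propositions. The first is a version of the
Conley conjecture, and is essentially contained in \cite{Gi,GG:gap}.

\begin{Proposition}\label{prop:visible}
Let $W$ be aspherical and $\Fix(\varphi)$ finite. For every sufficiently large
prime $l$ such that $\Fix(\varphi^l)$ is finite, there is a visible orbit of
minimal period~$l$.
\end{Proposition}

The point of the second is that $D$ does not depend on $k$.

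\begin{Proposition}\label{prop:shift}
Let $W$ be aspherical or monotone. For every $k\geq2$, every field $\F$, and
all windows $(a,b)$ and $(a+D,b+D)$, we have
$$
\iota\circ\sigma=\iota\colon\HF_*^{(a,\,b)}(H^{(k)};\F)\to
\HF_*^{(a+D,\,b+D)}(H^{(k)};\F).
$$
\end{Proposition}

The third says that $\sigma$ is non-trivial on a range of windows that grows
with the period.

\begin{Proposition}\label{prop:smith}
Let $W$ be aspherical, $l>1$, and $\Fix(\varphi^l)$ finite. Let $x$ be a
visible orbit of minimal period $l$ and action $c$, and choose $\beta>0$ so
that
$$
\CS(H^{(l)})\cap(c-\beta,c+\beta)=\{c\}.
$$
Then, for every sufficiently large prime $p$ such that $\Fix(\varphi^{lp})$ is
finite, $\sigma$ is not unipotent on $\HF_*^{(a,\,b)}(H^{(lp)};\F_p)$ for any
window with
$$
p(c-\beta)<a<pc<b<p(c+\beta).
$$
\end{Proposition}

We use Proposition \ref{prop:shift} through the following consequence.

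\begin{Lemma}\label{lemma:count}
Assume that $\sigma\neq\id$ on $\HF_*^{(a,\,b)}(H^{(k)};\F)$ for all windows
with $s-L<a<s<b<s+L$. Then $\CS(H^{(k)})$ has at least $L/D-1$ points in
$(s-L,s+L)$ other than $s$.
\end{Lemma}

\begin{proof}
Otherwise there are intervals $[a,a+D]\subset(s-L,s)$ and
$[b,b+D]\subset(s,s+L)$ which miss the spectrum. The map $\iota$ of Proposition
\ref{prop:shift} is then an isomorphism, and so $\sigma=\id$ for the window
$(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\Fix(\varphi)$ is finite. If $\Fix(\varphi^p)$ is infinite for all
large primes $p$, then $N(p)=\infty$ for these primes and we are done.
Otherwise, Proposition \ref{prop:visible} provides a prime $l$ and an orbit $x$
to which Proposition \ref{prop:smith} applies.

Let $p$ be a large prime. A point of $\Fix(\varphi^{lp})$ outside the finite
set $\Fix(\varphi^l)$ has minimal period $p$ or $lp$. Thus we may assume that
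$\Fix(\varphi^{lp})$ is finite. By Lemma \ref{lemma:count} with $s=pc$ and
$L=p\beta$, at least $p\beta/D-1$ action values of $H^{(lp)}$ lie outside
$p\,\CS(H^{(l)})$. For large $p$, an $l$-periodic orbit with contractible
$p$-th iteration is itself contractible, so none of these values is attained on
$\Fix(\varphi^l)$. Different values are attained on different orbits of
$\varphi$. Therefore
$$
N(p)+N(lp)\geq p\beta/D-1,
$$
where $\beta$ and $D$ are independent of $p$.
\end{proof}

\section{Proof of Proposition \ref{prop:visible}}\label{sec:visible}

Suppose that the assertion fails for infinitely many primes $l$. For the large
primes among them, every visible $l$-periodic orbit is the iteration of a
contractible one-periodic orbit. Since $\HF_n(H^{(l)};\Q)\neq0$, properties
(LF1) and (LF2) give a one-periodic orbit $\gamma$ such that
$$
\HFL_n(H^{(l)},\gamma^{(l)};\F_2)\neq0
$$
for infinitely many primes $l$. By \cite[Section 5]{GG:gap}, this condition
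implies that $\gamma$ is a symplectically degenerate maximum in the sense of
\cite[Definition 4.1]{Gi}.

Let $c$ be the action of $\gamma$. According to \cite[Proposition 4.7]{Gi}, for
any $\epsilon>0$ and every sufficiently large $l$ there is
$\delta\in(0,\epsilon)$ with
\begin{equation}\label{eq:sdm}
\HF_{n+1}^{(lc+\delta,\,lc+\epsilon)}(H^{(l)};\F)\neq0,
\end{equation}
where $\F=\F_2$. (The end-points may be moved slightly off the spectrum.)

The same holds for $\F=\Q$, for the following reason. After composing the flow
with a loop, which does not affect the filtered homology,
\cite[Section 7]{Gi} constructs Hamiltonians $H_-\leq H\leq H_+$ with these
properties. In the window $(lc-\delta,lc+\epsilon)$, the Floer complex of a
perturbation of $H_\pm^{(l)}$ has exactly one generator $e_\pm$ of degree $n$
and exactly one generator $f_\pm$ of degree $n+1$. Their actions lie,
respectively, below and above $lc+\delta$. Modulo two, $\partial f_\pm=e_\pm$,
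and the monotone continuation map sends $f_+$ to $f_-$.

Over $\Z$ these three coefficients are therefore odd, and in particular
non-zero. As $\partial^2=0$, no non-zero multiple of $f_-$ is a boundary. Hence
the continuation map is non-zero over $\Q$ in degree $n+1$ for the window
$(lc+\delta,lc+\epsilon)$. It factors through the homology of $H^{(l)}$, which
proves \eqref{eq:sdm} over $\Q$.

By (LF1), there is a visible $l$-periodic orbit with action in
$(lc,lc+\epsilon)$. This interval misses $l\,\CS(H)$ for large $l$, because
$\CS(H)$ is finite. Thus the orbit is not an iteration, a contradiction. \qed

\section{Proof of Proposition \ref{prop:shift}}\label{sec:shift}

\subsection{Continuation maps}
Consider a one-form $K=F\,ds+G\,dt$ on $\R\times S^1_k$ with values in
$C^\infty(W)$, equal to $H_t\,dt$ for large $|s|$. Counting solutions of
$(dv-X_K)^{0,1}=0$ gives a continuation map from the Floer complex of $H^{(k)}$
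to itself. In all forms used below, $F$ and $G$ Poisson commute, so that the
curvature is $\partial_sG-\partial_tF$. By the energy identity (see, e.g.,
\cite[Section 8.1]{MS}), a solution from $x$ to $y$ satisfies
$$
A(y)\leq A(x)+e(K),\qquad
e(K)=\int_{\R\times S^1_k}\max_W(\partial_sG-\partial_tF)\,ds\,dt .
$$
This holds for any complex structure on the cylinder.

The same estimate applies to the solutions counted by a chain homotopy. Hence
two forms joined by a path along which $e(K)\leq2\|H\|$ induce the same map
$\HF_*^{(a,\,b)}\to\HF_*^{(a+D,\,b+D)}$. The margin $D-2\|H\|=1$ absorbs the
small perturbations needed for non-degeneracy and transversality.

Fix a smooth function $r\colon\R\to[0,1]$, equal to $0$ near $(-\infty,0]$ and
to $1$ near $[1,\infty)$, and set $t'=t+r(s)$. The forms
$$
K^0=H_t\,dt\quad\text{and}\quad K^1=H_{t'}\,dt'
$$
have zero curvature. The first induces $\iota$, and the second induces
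$\iota\circ\sigma$. Indeed, in the coordinates $(s,t')$ the form $K^1$ becomes
$K^0$, while the complex structure of the cylinder is altered only over
$0\leq s\leq1$. Deforming it back to the standard one, we see that in these
coordinates the map is $\iota$. Since $t'=t$ at the negative end and $t'=t+1$
at the positive end, in the original coordinates the map is
$\iota\circ\sigma$.

It remains to join $K^0$ to $K^1$ by a path with $e(K)\leq2\|H\|$.

\subsection{A family of forms}
For $j\in\Z/k$, let $h_j(t)$ be the $k$-periodic Hamiltonian equal to $H_t$ for
$t\in[j,j+1]$ and to zero elsewhere. It is smooth and non-negative, and
$H^{(k)}=\sum_jh_j$. Take coefficients $\xi_j,\eta_j\in[0,1]$ such that
\begin{equation}\label{eq:disjoint}
\eta_j\xi_j=\eta_j\xi_{j-1}=0\quad\text{for all $j$,}
\end{equation}
and define, on $[0,1]\times S^1_k$,
$$
K_{\xi,\eta}=\sum_j\xi_j\,h_j(t)\,dt+\sum_j\eta_j\,h_j(t')\,dt'.
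$$
Every term has zero curvature. The terms within each sum have disjoint supports
in the cylinder, and the support of $h_j(t')$ can meet that of $h_i(t)$ only
for $i=j$ or $i=j-1$. By \eqref{eq:disjoint}, all non-zero terms have disjoint
supports, and so $K_{\xi,\eta}$ has zero curvature.

Near $s=0$ and $s=1$ the form equals $G_-\,dt$ and $G_+\,dt$, respectively,
where
$$
G_-=\sum_j(\xi_j+\eta_j)h_j,\qquad G_+=\sum_j(\xi_j+\eta_{j+1})h_j .
$$
Again by \eqref{eq:disjoint}, all coefficients here lie in $[0,1]$, and thus
$G_\pm\leq H^{(k)}$. Extend the form to $s\leq0$ by a monotone linear homotopy
from $H^{(k)}$ to $G_-$, and to $s\geq1$ by a monotone linear homotopy from
$G_+$ to $H^{(k)}$. The first homotopy is decreasing and has non-positive
curvature. The second gives
\begin{equation}\label{eq:deficit}
e(K_{\xi,\eta})\leq\Big(k-\sum_j\xi_j-\sum_j\eta_j\Big)\|H\|.
\end{equation}

\subsection{The path}
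Start with $\xi\equiv1$ and $\eta\equiv0$, which gives $K^0$. Change one
coefficient at a time, in the following order:
\begin{itemize}
\item lower $\xi_0$ to $0$;
\item for $j=1,\dots,k-1$ in turn, lower $\xi_j$ to $0$ and then raise $\eta_j$
to $1$;
\item raise $\eta_0$ to $1$.
\end{itemize}
We end with $\xi\equiv0$ and $\eta\equiv1$, which gives $K^1$. Each $\eta_j$ is
raised only after $\xi_{j-1}$ and $\xi_j$ have vanished, so
\eqref{eq:disjoint} holds throughout. The factor in parentheses in
\eqref{eq:deficit} rises from $0$ to $1$, then oscillates between $1$ and $2$,
and finally returns to $0$. Hence $e(K)\leq2\|H\|$ along the path. \qed

\section{Proof of Proposition \ref{prop:smith}}\label{sec:smith}

Take $p$ so large that the assumptions of Section \ref{sec:tate} hold and (LF3)
applies to every point of $\Fix(\varphi^l)$. Set $k=lp$, and choose a window
$I_0=(a_0,b_0)$, with $a<a_0<pc<b_0<b$, in which $pc$ is the only action value
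of $H^{(k)}$.

\subsection{The small window}
We first show that $(\CT^{I_0})^\sharp\neq0$. By (LF1),
$$
V^{I_0}=\bigoplus_yV_y,\qquad V_y=\HFL_*(H^{(k)},y;\F_p),
$$
where $y$ ranges over the $k$-periodic orbits with action $pc$. The summands
with $\varphi^l(y)\neq y$ are freely permuted by $\tau$, and do not contribute
to $\hH$. The remaining points $y$ form the set $Y$ of contractible
$l$-periodic orbits with action $c$. Using (T2), (LF3), (LF1) and (T3), in this
order, we obtain
\begin{align*}
\dim\CT^{I_0}&\leq\sum_{y\in Y}\dim\hH(V_y)
\leq2\sum_{y\in Y}\dim V_y\\
&=2\sum_{y\in Y}\dim\HFL_*(H^{(l)},y;\F_p)\\
&=2\dim\HF_*^{I_0/p}(H^{(l)};\F_p)=\dim\CT^{I_0}.
\end{align*}
Both inequalities are therefore equalities. The first equality shows that the
associated graded space in (T2) is all of $\bigoplus_{y\in Y}\hH(V_y)$. The
second shows that $\dim\hH(V_y)=2\dim V_y$ for every $y\in Y$.

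Since $x$ is visible, $V_x\neq0$ by (LF2) and (LF3). Thus the summands
$\hH(V_y)$ of the $l$ distinct points $y=x,\varphi(x),\dots,\varphi^{l-1}(x)$
are non-zero, and $\sigma$ permutes them cyclically. By Lemma
\ref{lemma:cyclic}, $(\CT^{I_0})^\sharp\neq0$.

\subsection{Enlarging the window}
The intervals $(a,a_0)$ and $(b_0,b)$ miss $p\,\CS(H^{(l)})$. By (T3),
$$
\CT^{(a,\,a_0)}=0=\CT^{(b_0,\,b)},
$$
and (T1) gives $\sigma$-equivariant isomorphisms
$$
\CT^{(a,\,b)}\longleftarrow\CT^{(a,\,b_0)}\longrightarrow\CT^{I_0}.
$$
Hence $\sigma$ is not unipotent on $\CT^{(a,\,b)}$. By (T2), it is not
unipotent on $\hH(V^{(a,\,b)})$, and therefore not on $V^{(a,\,b)}$. This
proves the proposition and completes the proof of Theorem \ref{thm:main}. \qed

\section{Proofs of Theorems \ref{thm:monotone} and \ref{thm:log}}
\label{sec:further}

\subsection{Proof of Theorem \ref{thm:monotone}}
Because of recapping, different action values may now belong to the same orbit,
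so we count dimensions instead. Let $x$ be the given orbit of minimal period
$l$. The set $\CS(H^{(l)})$ is discrete and $\lambda$-periodic. Let $\beta>0$
be the least distance between two of its points. Take a large prime $p$ and set
$k=lp$. Choose $I=(a,b)$ with
$$
p\beta/2\leq b-a<p\beta,
$$
so that $I$, $I+D$ and $I+2D$ are windows. For $s\in\CS(H^{(k)})$, let $I_s$ be
a window containing $s$ and no other action value.

\subsubsection{A lower bound for $(\CT^I)^\sharp$}
The Tate complex over the Novikov field splits, as a filtered complex, into
elementary complexes corresponding to its bars; see \cite{UZ}. By (T4), every
bar of positive length has length at least $p\beta$, so no such bar has both
end-points in $I$. Consequently,
$$
\dim\CT^I=\sum_{s\in I}\dim\CT^{I_s}.
$$
The connecting maps of the triangles (T1) inside $I$ must then vanish, and the
same identity holds for the spaces $(\,\cdot\,)^\sharp$.

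In the window $I_s$ only trajectories of zero energy contribute. These join an
orbit to its images under powers of $\tau$, which have the same index. For
degree reasons, only the component of weight one of the differential survives,
and $\CT^{I_s}=\hH(V^{I_s})$. Here $V^{I_s}$ has as a basis the capped orbits
with action $s$, and each of them that is fixed by $\tau$ contributes a
two-dimensional summand to $\hH(V^{I_s})$.

If $s$ is the action of the $p$-th iteration of $x$ with some capping, Lemma
\ref{lemma:cyclic} gives $(\CT^{I_s})^\sharp\neq0$. Such values $s$ form a
progression with step $\lambda$. Thus
\begin{equation}\label{eq:lower}
\dim(\CT^I)^\sharp\geq\frac{p\beta}{2\lambda}-1.
\end{equation}

\subsubsection{An upper bound}
Let $\CQ^I$ be the homology of the subquotient of the Tate complex formed by
the weights $0$ and $1$. There is an exact sequence
\begin{equation}\label{eq:cone}
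0\to\coker(1-\tau|_{V^I})\to\CQ^I\to\ker(1-\tau|_{V^I})\to0,
\end{equation}
which is compatible with $\sigma$ and $\iota$, and the spaces $\CQ^I$ form
exact triangles as in (T1). The two summands of $\hH(V^I)$ are subquotients of
the outer terms of \eqref{eq:cone}. By (T2),
$$
\dim(\CT^I)^\sharp\leq\dim(\CQ^I)^\sharp .
$$

By Proposition \ref{prop:shift}, the map $\iota$ that shifts a window by $D$
vanishes on $V^\sharp$. Applying this twice to \eqref{eq:cone}, we see that
$\iota\colon\CQ^I\to\CQ^{I+2D}$ vanishes on $(\CQ^I)^\sharp$. This map factors
through $\CQ^{(a,\,b+2D)}$, and the exact triangles bound its kernel:
$$
\dim(\CQ^I)^\sharp\leq\dim\CQ^{(a,\,a+2D)}+\dim\CQ^{(b,\,b+2D)}.
$$

Each term on the right is at most the sum of $\dim\CQ^{I_s}$ over the action
values $s$ in its window. By \eqref{eq:cone}, $\dim\CQ^{I_s}$ is twice the
number of $\tau$-orbits of generators with action $s$. An orbit of $\varphi$ in
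$\Fix(\varphi^k)$ splits into at most $l$ orbits of $\varphi^l$, and each of
these has at most $2D/\lambda+1$ cappings with action in a window of length
$2D$. Hence
$$
\dim(\CT^I)^\sharp\leq4l\Big(\frac{2D}{\lambda}+1\Big)
\sum_{d\mid l}\big(N(d)+N(dp)\big).
$$
The numbers $N(d)$, $d\mid l$, are finite and independent of $p$. Comparison
with \eqref{eq:lower} proves the linear bound, and summation over $p$ gives
\eqref{eq:growth}. \qed

\subsection{Proof of Theorem \ref{thm:log}}
Here the Lefschetz formula replaces Smith theory, which allows composite
iterations. Choose $\beta$ as in Proposition \ref{prop:smith}. Let $M$ be an
even integer divisible by the order in $\pi_1(W)$ of every $l$-periodic orbit
of finite order. Let $k=lm$ with $m\equiv1\pmod M$. Then $k$ is odd, and an
$l$-periodic orbit is contractible if and only if its $m$-th iteration is.

Consider a window with $m(c-\beta)<a<mc<b<m(c+\beta)$, and perturb $H$
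one-periodically to make $H^{(k)}$ non-degenerate. On the Floer complex over
$\Q$, the map $\sigma$ is the sum of the signed permutation given by the shift
and of terms that strictly decrease the action. The order of this signed
permutation divides the odd number $k$. Hence a generator fixed up to sign by
one of its powers is fixed with sign $+1$.

The supertraces of $\sigma^l$ and $\sigma$ on $\HF_*^{(a,\,b)}(H^{(k)};\Q)$
therefore differ by the number of generators of minimal period $l$, counted
with the parity of the index. This parity does not change under odd iterations,
so the difference is non-zero by hypothesis. In particular, $\sigma\neq\id$,
and Lemma \ref{lemma:count} gives $\sum_{d\mid k}N(d)\geq m\beta/D-1$. Summing
over $k$, we find that
$$
\sum_{j\leq T}P(T/j)=\sum_{k\leq T}\sum_{d\mid k}N(d)\geq\const\cdot T^2
$$
for large $T$. If $P(T)$ were $o(T^2)$, the left hand side would be $o(T^2)$ as
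well. \qed

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

We start with an integrable map and break its circles of periodic points one by
one, in such a way that few new circles appear.

Let $\psi$ be a Hamiltonian diffeomorphism of a closed surface. A \emph{twist
circle} is the core $\{\rho=0\}$ of an annulus $U$ with symplectic coordinates
$(\rho,\vartheta)\in(-\epsilon,\epsilon)\times\R/\Z$ such that, for some
$d\geq1$, the sets $U,\psi(U),\dots,\psi^{d-1}(U)$ are disjoint and
\begin{equation}\label{eq:twist}
\psi^d(\rho,\vartheta)=\big(\rho,\ \vartheta+a/b+h'(\rho)\big).
\end{equation}
Here $a/b$ is in lowest terms, $h(0)=h'(0)=0$, and $h''\neq0$. The points of
the circle have minimal period $db$, which we call the period of the circle.

We say that $\psi$ is \emph{tame} if its periodic points form finitely many
orbits that are non-degenerate under all iterations, together with twist
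circles, finitely many of each period. Let $n_\psi(k)$ be the number of
$\psi$-orbits of twist circles of period $k$.

\subsection{The initial map}
Take a Morse function which, in Darboux coordinates and up to additive
constants, equals $xy$ near each saddle and $\pm(\rho+\rho^2)$, where
$\rho=\pi(x^2+y^2)$, near each extremum. Its non-constant closed orbits fill
finitely many annuli. On each annulus the frequency, i.e., the inverse of the
period, is bounded and has non-zero derivative near the ends. Near an extremum
this is explicit. Near a singular level $E_0$, the period on the level $E$ is a
positive multiple of $-\log|E-E_0|$ plus a smooth function.

Perturb the function in a compact part of each annulus, as a function of the
action variable, so that the frequency has finitely many critical points. Then
multiply it by a generic constant, so that the critical values of the frequency
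and the frequencies at the extrema are irrational. The time-one map $\psi_0$ is
tame. Counting fractions with denominator $k$ on each interval of monotonicity
of the frequency, we get $n_{\psi_0}(k)\leq C_0k$ for some $C_0$.

\subsection{Breaking a circle}

\begin{Lemma}\label{lemma:break}
Let $\psi$ be tame, with a twist circle of period $k_0$, and let $\kappa>0$.
There is an arbitrarily $C^\infty$-small Hamiltonian, with time-one map $\chi$,
such that $\psi'=\psi\chi$ is tame and has the following properties. Its
non-degenerate orbits are those of $\psi$ and two more, both of minimal period
$k_0$. One orbit of twist circles of period $k_0$ disappears, and apart from
this $n_{\psi'}(k)$ exceeds $n_\psi(k)$ by a number between $0$ and $\kappa k$.
\end{Lemma}

\begin{proof}
We use \eqref{eq:twist} and assume that $h''>0$. The other case is obtained by
changing the signs of the Hamiltonians below. Let $g(\rho)$ be a cut-off
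function with compact support in $(-\epsilon,\epsilon)$, equal to one near $0$.
For small $\delta>0$, set
$$
F=h(\rho)-\delta g(\rho)\cos(2\pi b\vartheta).
$$
Let $\chi=\varphi_h^{-1}\varphi_F$ on $U$ and $\chi=\id$ elsewhere. Then
$(\psi')^d=R\varphi_F$ on $U$, where the rotation $R$ by $a/b$ commutes with
the flow of $F$.

The critical points of $F$ are $b$ minima and $b$ saddles on $\{\rho=0\}$. They
give two orbits of $\psi'$ of minimal period $db=k_0$. The separatrices
$\{F=\delta\}$ contain no other periodic points. They bound $b$ discs, which
are cyclically permuted by $R$. The rest of $U$ consists of two annuli foliated
by the levels $\{F=E\}$, which are graphs over the $\vartheta$-circle.

\emph{The annuli.} The period of the flow of $F$ on such a graph is
$$
\Pi(E)=\int_0^1\frac{d\vartheta}{|\partial_\rho F|}.
$$
While the graph lies in the region where $g\equiv1$, we have
$\Pi'(E)=-\int h''|h'|^{-3}\,d\vartheta<0$. The other graphs are bounded away
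from $\rho=0$, and for them $\Pi'<0$ when $\delta$ is small, because this is so
for $\delta=0$. Thus, on each annulus, the frequency has non-zero derivative
and runs from zero to its unperturbed boundary value. The twist circles of
$\psi$ in $U$ other than the core are therefore replaced, one for one, by twist
circles of $\psi'$ with the same periods.

\emph{The discs.} Substitute $h(\rho)=\delta y^2/2$, so that
$d\rho=\sqrt\delta\,w(\sqrt\delta y)\,dy$ with $w$ smooth, positive and
independent of $\delta$. Write $w(z)+w(-z)=2w(0)+z^2w_1(z)$ with $w_1$ smooth.
For $-1<e<1$, the upper half of the level $F=\delta e$ in a disc is given by
$y=\sqrt{2(e+\cos2\pi b\vartheta)}$. The period $\Pi$ on this level satisfies
$$
\sqrt\delta\,\Pi=2w(0)\,\Pi_0(e)+\delta\int y\,w_1(\sqrt\delta y)\,d\vartheta,
\qquad\Pi_0(e)=\int\frac{d\vartheta}{y}.
$$
Up to a constant factor, $\Pi_0$ is the complete elliptic integral
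$$
\sum_{j\geq0}\binom{2j}{j}^2\Big(\frac{1+e}{32}\Big)^j,
$$
and a term-by-term comparison gives $\Pi_0'\geq\Pi_0/8$. Since
$\partial_ey=1/y$ and $y$ vanishes at the ends of the interval of integration,
the $e$-derivative of the second summand is $O(\delta)\,\Pi_0$, uniformly in
$e$. Hence $\partial_e\Pi>0$ for small $\delta$.

It follows that the frequency decreases, with non-zero derivative, from
$\nu=\const\cdot\sqrt\delta$ at the centre of the disc to zero at its boundary.
Choose $\delta$ so that $\nu$ is irrational and $\nu<\kappa$. Then both new
orbits are non-degenerate under all iterations. The first return map of a disc
is $(\psi')^{db}=\varphi_F^b$. The new orbits of twist circles of period
$k=dbq$ thus correspond to the reduced fractions with denominator $q$ in
$(0,b\nu)$. There are at most $b\nu q\leq\kappa k$ of them.
\end{proof}

\subsection{The limit}
For $i\geq1$, obtain $\psi_i$ from $\psi_{i-1}$ by applying Lemma
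\ref{lemma:break} to a twist circle of the smallest period $k_i$ present, with
$\kappa<\min\{2^{-i},1/k_i\}$. The circles created at this step have period
greater than $k_i$. Hence $k_i$ is non-decreasing and tends to infinity. Over
the whole process, at most $(C_0+1)k$ orbits of circles of period $k$ occur,
and each is eventually replaced by two orbits of minimal period $k$.

Once $k_{i+1}>k$, the maps $\psi_i^j$ with $j\leq k$ are non-degenerate. The
numbers $N(1),\dots,N(k)$ are then constant on a closed $C^1$-neighborhood of
$\psi_i$. We take the successive perturbations so small that all later maps
stay in these neighborhoods and the generating Hamiltonians converge in
$C^\infty$. The limit is a Hamiltonian diffeomorphism with finitely many fixed
points and with $N(k)\leq2(C_0+1)k$ for all $k>1$. \qed

\end{document}
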